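\documentclass[a4paper,leqno]{amsart}
\usepackage{amsmath,amssymb,enumerate}

\newtheorem{theo}{Theorem}
\newtheorem{lemm}{Lemma}
\newtheorem{coro}{Corollary}
\newtheorem{prob}{Problem}
\theoremstyle{definition}
\newtheorem{defi}{Definition}
\newtheorem{rema}{Remark}

\newcommand{\vep}{\varepsilon}
\newcommand{\bR}{\mathbb R}
\newcommand{\bN}{\mathbb N}
\newcommand{\bZ}{\mathbb Z}
\newcommand{\bQ}{\mathbb Q}
\newcommand{\bE}{\mathbb E}
\newcommand{\cc}{\mathsf c}
\newcommand{\cl}{\mathsf c^{\mathrm{lin}}}
\newcommand{\norm}[1]{\|#1\|}
\newcommand{\ip}[1]{\langle #1\rangle}

\begin{document}

\title{The metric Kadec--Pe\l czy\'nski problem and snowflakes of $L_p$}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{bi-Lipschitz embeddings, snowflakes, doubling spaces, Ribe program}
\subjclass[2020]{46B85, 46B80, 46E30, 51F30}

\begin{abstract}
We settle the metric Kadec--Pe\l czy\'nski problem. If a metric space embeds bi-Lipschitzly into $L_p$ and into $L_q$, where $1\le p<q<\infty$ and $q>2$, then all of its snowflakes embed bi-Lipschitzly into Hilbert space. Consequently, for $p>2$ the $\theta$-snowflake of $L_p$ embeds into $L_q$ only if $\theta=p/q$. In particular no snowflake of $L_p$ embeds into $L_p$, which answers a longstanding question. Without snowflaking there is no such theorem: we determine all sets of the form $\{p: M\text{ embeds into }L_p\}$, and realize each of them by a compact doubling space. One of these spaces embeds into $L_p$ exactly when $p\ne2$. This answers questions of Naor and Young.
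\end{abstract}

\maketitle

\section{Introduction}

The classical theorem of Kadec and Pe\l czy\'nski \cite{KP} says that a subspace of $L_q$, $2<q<\infty$, is either isomorphic to a Hilbert space or contains $\ell_q$. Hence a Banach space that embeds into $L_q$ and also into $L_p$ for some $p<q$ is Hilbertian, and so embeds into every $L_r$. The Ribe program suggests the following question, which circulated for many years before it appeared in \cite{NY22}; see also \cite[Remark 2]{BSS}.

\begin{prob}[Metric Kadec--Pe\l czy\'nski problem]\label{prob:KP}
Let $1\le p<r<q<\infty$. If a metric space embeds into $L_p$ and into $L_q$, must it embed into $L_r$?
\end{prob}

Embeddings are bi-Lipschitz unless stated otherwise, Banach spaces are real, and $L_p=L_p[0,1]$. We write $\cc_Y(M)$ for the infimum of the distortions of embeddings of $M$ into $Y$, and $\cc_p=\cc_{L_p}$. A metric space is \emph{$K$-doubling} if each bounded subset can be covered by $K$ sets of at most half its diameter.

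The answer to Problem \ref{prob:KP} is trivially positive if $q\le 2$ or $p=2$, since one of the two spaces then embeds linearly into $L_r$. Naor and Young obtained counterexamples at the endpoint $p=1$ from their analysis of the $3$-dimensional Heisenberg group.

\begin{theo}[\cite{NY22}]\label{theo:NY}
For each $2<s\le4$ there is a doubling space that embeds into $\ell_1$ and into $\ell_q$ for all $q\ge s$, but into no $L_r$ with $1<r<s$.
\end{theo}

Their obstruction is the power type of uniform convexity, as it is for the doubling subsets of $\ell_q$ in \cite{LN,BGN,BSS}. This invariant does not distinguish $L_2$ from $L_p$ when $1<p<2$, and the reflexive range $p>1$ remained open. In \cite[Section 1.1.2]{NY22} Naor and Young speculate that the answer is negative for $1<p<r=2<q$, and ask whether a weaker positive statement survives. They also ask how complicated the set
\[
\mathcal S(M)=\{p\in[1,\infty):\cc_p(M)<\infty\}
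\]
can be.

A second problem turns out to be closely related. For $0<\theta<1$, the \emph{$\theta$-snowflake} of $(M,d)$ is $(M,d^\theta)$. When $p\le2$ every snowflake of $L_p$ embeds into $L_p$. For all $p<q$, Mendel and Naor \cite[Remark 5.10]{MN} embedded the $\frac pq$-snowflake of $L_p$ isometrically into $L_q$. For $2<p<q$, Naor \cite{Na16} proved that no larger exponent is possible, by sharpening the metric $X_p$ inequalities of \cite{NS}. Smaller exponents were not ruled out.

\begin{prob}[{\cite[Question 1.9]{NS}}]\label{prob:snow}
Let $2<p\le q<\infty$. Can the $\theta$-snowflake of $L_p$ embed into $L_q$ for some $\theta<p/q$? In particular, does some snowflake of $L_p$ embed into $L_p$?
\end{prob}

The case $p=q$ is described as longstanding in \cite{NS,Na21}. Naor \cite[Question 36]{Na21} even asks whether there is any infinite-dimensional Banach space that fails to contain one of its own snowflakes.

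Our first result is a nonlinear Kadec--Pe\l czy\'nski theorem.

\begin{theo}\label{theo:positive}
Let $1\le p<q<\infty$ with $q>2$, and let $D\ge1$. There is $C=C(p,q,D)$ such that the following holds whenever $(M,d)$ embeds with distortion at most $D$ into both $L_p$ and $L_q$.
\begin{enumerate}
\item For every $\tau>0$ there is a $1$-Lipschitz map $\phi_\tau\colon M\to\ell_2$ with $\norm{\phi_\tau(x)-\phi_\tau(y)}\ge\tau/C$ whenever $d(x,y)\ge\tau$.
\item For every $0<\theta<1$ we have $\cc_2(M,d^\theta)\le C/\sqrt{\theta(1-\theta)}$.
\end{enumerate}
\end{theo}

Assertion (1) says that $M$ threshold-embeds into Hilbert space in the sense of Ding, Lee and Peres \cite{DLP}. Assertion (2) solves Problem \ref{prob:snow}.

\begin{coro}\label{coro:snow}
Let $2<p<\infty$, $1\le q<\infty$ and $0<\theta<1$. The $\theta$-snowflake of $L_p$, or of $\ell_p$, embeds into $L_q$ if and only if $\theta=p/q$.
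\end{coro}

Our second result shows that the picture is entirely different for $\theta=1$. Apart from a semicontinuity condition, the only restrictions on $\mathcal S(M)$ come from the linear embeddings between $L_p$-spaces.

\begin{theo}\label{theo:spectrum}
A set $S\subset[1,\infty)$ equals $\mathcal S(M)$ for some metric space $M$ if and only if
\begin{enumerate}[(a)]
\item $S$ is an $F_\sigma$ set,
\item $[1,p]\subset S$ whenever $p\in S\cap[1,2]$, and
\item $S=[1,\infty)$ if $2\in S$.
\end{enumerate}
In that case $M$ can be chosen compact and $K$-doubling, where $K$ is a universal constant.
\end{theo}

Thus Problem \ref{prob:KP} has a negative answer in every nontrivial case. There is a compact doubling space that embeds into $L_p$ for all $p\neq2$ but not into Hilbert space. There is another that embeds into $L_p$ exactly when $p$ is a rational number greater than $2$. The mechanism is not specific to $L_p$.

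\begin{theo}\label{theo:Banach}
Let $X_1,\dots,X_m$ be infinite-dimensional Banach spaces. There is a compact $K$-doubling space $M$, with $K$ universal, that embeds into every $X_i$ and has the following property. It embeds into a superreflexive space $Y$ if and only if some $X_i$ is crudely finitely representable in $Y$.
\end{theo}

Theorem \ref{theo:positive} and Corollary \ref{coro:snow} are proved in Section \ref{sec:positive}. As in \cite{KP}, the starting point is that $k$ disjointly supported unit vectors add up to norm $k^{1/p}$ in $L_p$ and to norm $k^{1/q}$ in $L_q$. So $M$ contains no long path whose increments are almost disjoint in both spaces. A derivation argument turns this into a density that depends continuously on the point of $M$, and this density replaces the single change of density of the linear theory.

Theorems \ref{theo:spectrum} and \ref{theo:Banach} are proved in Section \ref{sec:negative}, which is independent of Section \ref{sec:positive}. The construction builds on OpenAI's recent negative solution of the Lang--Plaut problem \cite{OAI}. From that work we take the sheets displaced over recurring periodic patterns, the unequal widths, the covering argument, and the lexicographic maximum of derivatives. The last of these is a form of the self-improvement argument of \cite{JS,BSS}. The set in \cite{OAI} lies in Hilbert space, any two of its colors meet, and the obstruction is a volume bound in a finite-dimensional target. We use a three-dimensional majority rule under which only prescribed colors meet, and we extract a linear operator into an ultrapower of the target.

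\section{Hilbertian snowflakes of common subsets of $L_p$ and $L_q$}\label{sec:positive}

Fix $p,q,D$ and $M$ as in Theorem \ref{theo:positive}. In this section all constants, including those hidden in $\lesssim$, depend only on $p,q,D$.

\subsection{Paths with almost disjoint increments}

Let $\Omega$ be the disjoint union of two copies $\Omega_p,\Omega_q$ of $[0,1]$. For $s\in\{p,q\}$ choose $F_s\colon M\to L_s(\Omega_s)$ with
\[
d(x,y)\le\norm{F_s(x)-F_s(y)}_s\le Dd(x,y).
\]
Let $F(x)$ be the function on $\Omega$ that equals $F_s(x)$ on $\Omega_s$. In pointwise formulas, $s$ stands for $p$ on $\Omega_p$ and for $q$ on $\Omega_q$. Let $H_+$ be the cone of nonnegative functions in $L_2(\Omega)$. As in the Mazur map, put
\[
m(x,y)=|F(x)-F(y)|^{s/2}\in H_+.
\]
For real $a,b$ we have $(|a|^{s/2}-|b|^{s/2})^2\le\big||a|^s-|b|^s\big|\le s(|a|+|b|)^{s-1}|a-b|$. H\"older's inequality therefore gives
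\begin{equation}\label{eq:m}
\norm{m(x,z)-m(x',z)}_2\lesssim d(x,x')^{1/2}\qquad\text{if } d(x,z),\,d(x',z)\le4.
\end{equation}

Call a pair $(x,y)$ a \emph{step} if $\frac12\le d(x,y)\le3$. There is a constant $\beta$ such that $\norm{m(x,y)}_2\le\beta$ for all steps. Fix an integer $k$ with $k^{1/p-1/q}>14D^2$, and put $\eta=k^{-1}(4k)^{-q}$.

\begin{lemm}\label{lemm:paths}
If $(x_0,x_1),\dots,(x_{k-1},x_k)$ are steps, then $\ip{m(x_{i-1},x_i),m(x_{j-1},x_j)}>\eta$ for some $i\ne j$.
\end{lemm}

\begin{proof}
Suppose not, and put $a_i=F(x_i)-F(x_{i-1})$. Let $a_i'(\omega)=a_i(\omega)$ if $i$ is the first index that maximizes $|a_i(\omega)|$, and $a_i'(\omega)=0$ otherwise. The $a_i'$ have disjoint supports, and $|a_i-a_i'|^s\le\sum_{j\ne i}|a_ia_j|^{s/2}$ pointwise. Hence for both values of $s$,
\[
\norm{a_i-a_i'}_{L_s(\Omega_s)}\le(k\eta)^{1/s}\le\frac1{4k},
\qquad\text{and so}\qquad
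\frac14\le\norm{a_i'}_{L_s(\Omega_s)}\le3D .
\]
Summing over $i$ we obtain
\[
\tfrac14k^{1/p}-\tfrac14\le\norm{F_p(x_k)-F_p(x_0)}_p\le D\norm{F_q(x_k)-F_q(x_0)}_q\le D\big(3Dk^{1/q}+\tfrac14\big).
\]
This gives $k^{1/p}\le14D^2k^{1/q}$, contrary to the choice of $k$.
\end{proof}

\subsection{A proof via a derivation argument}

The next lemma is the main step. It attaches a density to each point, in such a way that every increment of length about $1$ overlaps the density at one of its two endpoints.

\begin{lemm}\label{lemm:density}
There is a map $u\colon M\to H_+$ such that $\norm{u(x)}_2\lesssim1$ and $\norm{u(x)-u(x')}_2\lesssim d(x,x')^{1/4}$ for all $x,x'\in M$, and
\begin{equation}\label{eq:overlap}
\max\big\{\ip{m(x,y),u(x)},\ip{m(x,y),u(y)}\big\}\ge\tfrac12\qquad\text{if }1\le d(x,y)\le2.
\end{equation}
\end{lemm}

\begin{proof}
Put $A_0=M$. Let $A_{j+1}$ be the set of $x\in M$ with the following property: for every $v\in H_+$ with $\norm v_2\le k\beta$, there is $z\in A_j$ such that $(x,z)$ is a step and $\ip{m(x,z),v}\le\eta$.

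We claim that $A_k=\emptyset$. Otherwise start from $x_0\in A_k$. For $i=1,\dots,k$ obtain $x_i\in A_{k-i}$ by applying the definition at $x_{i-1}$ with $v=\sum_{1\le l<i}m(x_{l-1},x_l)$. All the functions involved are nonnegative, so $\ip{m(x_{i-1},x_i),m(x_{l-1},x_l)}\le\eta$ for all $l<i$. This contradicts Lemma \ref{lemm:paths}.

Let $\chi\colon[0,\infty)\to[0,1]$ be $2$-Lipschitz, equal to $1$ on $[1,2]$ and to $0$ outside $(\frac12,3)$. Put $\Lambda=2(k\beta/\eta)^2$. For $0\le j<k$, $x\in M$ and $v\in H_+$ define
\[
J_{j,x}(v)=\norm v_2^2+\Lambda\sup_{z\in A_j}\big(\chi(d(x,z))-\ip{m(x,z),v}\big)_+ ,
\]
with $\sup\emptyset=0$. Only steps $(x,z)$ contribute to the supremum, which is thus a continuous convex function of $v$ with values in $[0,1]$. So $J_{j,x}$ has a unique minimizer $u_j(x)$ on $H_+$. It satisfies $\norm{u_j(x)}_2^2\le J_{j,x}(0)\le\Lambda$, and by strong convexity
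\begin{equation}\label{eq:strong}
J_{j,x}(v)\ge J_{j,x}(u_j(x))+\norm{v-u_j(x)}_2^2\qquad(v\in H_+).
\end{equation}

Let $d(x,x')\le1$. A point $z$ that contributes to $J_{j,x}$ or to $J_{j,x'}$ is within distance $4$ of both $x$ and $x'$. By \eqref{eq:m}, $|J_{j,x}(v)-J_{j,x'}(v)|\lesssim d(x,x')^{1/2}$ whenever $\norm v_2^2\le\Lambda$. Apply \eqref{eq:strong} at $x$ with $v=u_j(x')$ and at $x'$ with $v=u_j(x)$, and add. The result is
\[
\norm{u_j(x)-u_j(x')}_2^2\lesssim d(x,x')^{1/2}.
\]
For $d(x,x')>1$ this holds by boundedness. Hence $u=u_0+\dots+u_{k-1}$ has the first two properties.

Finally let $1\le d(x,y)\le2$. Let $j<k$ be the largest index for which $A_j$ meets $\{x,y\}$, say $y\in A_j$. Then $x\notin A_{j+1}$. So there is $v\in H_+$ with $\norm v_2\le k\beta$ and $\ip{m(x,z),v}>\eta$ for all steps $(x,z)$ with $z\in A_j$. Therefore
\[
\Lambda\big(1-\ip{m(x,y),u_j(x)}\big)\le J_{j,x}(u_j(x))\le J_{j,x}(v/\eta)=\norm{v/\eta}_2^2\le\Lambda/2 .
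\]
Since $u(x)\ge u_j(x)$, this proves \eqref{eq:overlap}.
\end{proof}

We now read each coordinate $F(x)(\omega)$ at the resolution $u(x)(\omega)^{2/s}$.

\begin{lemm}\label{lemm:holder}
There is a map $\psi\colon M\to L_2(\Omega\times\bR)$ such that $\norm{\psi(x)}\lesssim1$ and $\norm{\psi(x)-\psi(y)}\lesssim d(x,y)^{1/8}$ for all $x,y\in M$, and $\norm{\psi(x)-\psi(y)}\gtrsim1$ if $1\le d(x,y)\le2$.
\end{lemm}

\begin{proof}
For $a\in\bR$ and $b\ge0$ let $\Theta_{a,b}=b^{(s-1)/2}\mathbf 1_{(a,a+b)}\in L_2(\bR)$, so that $\norm{\Theta_{a,b}}^2=b^s$. If $b\ge b'$, then
\begin{equation}\label{eq:theta}
\min\{b,|a-a'|\}^s\le\norm{\Theta_{a,b}-\Theta_{a',b'}}^2\le2b^{s-1}|a-a'|+b^s-b'^s .
\end{equation}
Indeed, let $I,I'$ be the two intervals. The lower bound holds because $|I\setminus I'|\ge\min\{b,|a-a'|\}$. For the upper bound, the middle term is at most
\[
\int|\Theta_{a,b}^2-\Theta_{a',b'}^2|\le b^{s-1}|I\triangle I'|+(b^{s-1}-b'^{s-1})b',
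\]
and $|I\triangle I'|\le2|a-a'|+b-b'$.

Define $\psi(x)(\omega,\cdot)=\Theta_{a,b}$ with $a=F(x)(\omega)$ and $b=u(x)(\omega)^{2/s}$. Then $\norm{\psi(x)}=\norm{u(x)}_2\lesssim1$. Put $w=\max\{u(x),u(y)\}$, so that $\norm w_2\lesssim1$. Integrating the upper bound in \eqref{eq:theta} and using H\"older's inequality on each $\Omega_s$, we get
\begin{align*}
\norm{\psi(x)-\psi(y)}^2&\le2\int_\Omega w^{2(s-1)/s}|F(x)-F(y)|+\int_\Omega|u(x)^2-u(y)^2|\\
&\lesssim d(x,y)+d(x,y)^{1/4}.
\end{align*}
As $\psi$ is bounded, the H\"older estimate follows. The lower bound in \eqref{eq:theta} gives $\norm{\psi(x)-\psi(y)}\ge\norm{\min\{w,m\}}_2$, where $m=m(x,y)$. If $1\le d(x,y)\le2$, then by \eqref{eq:overlap}
\[
\tfrac12\le\ip{w,m}\le\norm{\min\{w,m\}}_2\,\norm{\max\{w,m\}}_2\lesssim\norm{\min\{w,m\}}_2.\qedhere
\]
\end{proof}

It remains to make $\psi$ Lipschitz. We use the standard device of restricting to a net and extending (cf.\ \cite[Chapter 2]{BL}); Lipschitz extension is put to a related use in \cite{NR}. We need the following theorem, which combines \cite{Ba92} and \cite{NPSS}: for $2\le q<\infty$, every $L$-Lipschitz map from a subset of $L_q$ into a Hilbert space has an $e_qL$-Lipschitz extension to $L_q$, where $e_q$ depends only on $q$.

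\begin{proof}[Proof of Theorem \ref{theo:positive}]
Let $N$ be a maximal $\vep$-separated subset of $M$. The Lipschitz constant of $\psi|_N$ is $\lesssim\vep^{-7/8}$. Using $F_q$ and the extension theorem, extend $\psi|_N$ to a map $\tilde\psi$ on $M$ with Lipschitz constant $\lesssim\vep^{-7/8}$. Every point is within $\vep$ of $N$, so $\norm{\tilde\psi(x)-\psi(x)}\lesssim\vep^{1/8}$ for all $x$. If $\vep$ is a small enough constant, $\tilde\psi$ inherits the boundedness and the lower estimate of Lemma \ref{lemm:holder}.

Apply this to $(M,d/\tau)$ and rescale. We obtain a constant $c>0$ and, for every $\tau>0$, a $1$-Lipschitz map $\psi_\tau\colon M\to\ell_2$ that vanishes at a fixed base point, has range of diameter at most $\tau$, and satisfies
\[
\norm{\psi_\tau(x)-\psi_\tau(y)}\ge c\tau\qquad\text{if }\tau\le d(x,y)\le2\tau.
\]
The orthogonal sum $\phi_\tau=\bigoplus_{i\ge0}2^{-i-1}\psi_{2^i\tau}$ proves (1). For (2) we follow Assouad \cite{As} and take $\Phi=\bigoplus_{i\in\bZ}2^{-i(1-\theta)}\psi_{2^i}$. With $d=d(x,y)>0$,
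\[
\frac{c^2}{4}d^{2\theta}\le\norm{\Phi(x)-\Phi(y)}^2\le\sum_{2^i\le d}2^{2i\theta}+d^2\sum_{2^i>d}2^{-2i(1-\theta)}\lesssim\frac{d^{2\theta}}{\theta(1-\theta)}.\qedhere
\]
\end{proof}

\begin{rema}
For $p\le2$, Lemma \ref{lemm:holder} also follows from Schoenberg's classical embeddings of $L_p$ into Hilbert space. Lemmas \ref{lemm:paths} and \ref{lemm:density} are needed for $2<p<q$, which is the range relevant to Problem \ref{prob:snow}.
\end{rema}

\begin{rema}
Naor and Young \cite{NY22} ask whether, for $p<2<q$, the space $M$ embeds into Hilbert space with finite average distortion. By a standard dichotomy, (1) gives a positive answer. Let $\mu$ be a probability measure on $M$ with $0<\Delta^2=\iint d^2\,d\mu\,d\mu<\infty$. If every ball of radius $\Delta/4$ has measure at most $\frac12$, take $\phi=\phi_{\Delta/4}$. Otherwise take $\phi=(d(\cdot,z)-\Delta/4)_+$, where $z$ is the center of a ball of larger measure. This function vanishes on that ball and has $L_2(\mu)$-norm at least $\Delta/4$. In both cases $\phi$ is $1$-Lipschitz and $\iint\norm{\phi(x)-\phi(y)}^2d\mu\,d\mu\gtrsim\Delta^2$.
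\end{rema}

\subsection{Embeddability of snowflakes of $L_p$ into $L_q$}

\begin{proof}[Proof of Corollary \ref{coro:snow}]
By \cite[Remark 5.10]{MN}, the $\theta$-snowflake of $L_p$, and hence that of $\ell_p$, embeds into $L_{p/\theta}$. Suppose that the $\theta$-snowflake of $\ell_p$ also embeds into $L_q$ with $q\ne p/\theta$. The larger of $q$ and $p/\theta$ exceeds $2$, so by Theorem \ref{theo:positive} the $\frac\theta2$-snowflake of $\ell_p$ embeds into $\ell_2$. Then $\ell_p$ is uniformly homeomorphic to a subset of Hilbert space. For $p>2$ this is false, by a theorem of Aharoni, Maurey and Mityagin \cite{AMM}.
\end{proof}

\section{Embeddability obstruction via majority structures}\label{sec:negative}

For a finite-dimensional space $E$, let $\cl_Y(E)$ be the infimum of the distortions of linear embeddings of $E$ into $Y$. Recall that $X$ is crudely finitely representable in $Y$ if $\cl_Y$ is bounded on the finite-dimensional subspaces of $X$. We use the following standard facts; see \cite{BL}. A superreflexive space $Y$ has an equivalent uniformly convex norm. Its ultrapower $Y^{\mathcal U}$, for a free ultrafilter $\mathcal U$ on $\bN$, is reflexive, and $\cl_{Y^{\mathcal U}}=\cl_Y$. A Lipschitz map from an open subset of $\bR^n$ into a reflexive space is Fr\'echet differentiable almost everywhere, and on a segment it is the integral of its derivative.

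\subsection{Majority structures}

Let $V$ be a finite-dimensional normed space. Let $\Sigma\subset V\setminus\{0\}$ be nonempty, open, and invariant under multiplication by nonzero scalars. We build a doubling set whose differences, seen in $V$, stay close to $\Sigma$, and which still remembers the linear structure of $V$.

Let $V_\bQ$ be the set of rational vectors with respect to some basis. Enumerate as $P_1,P_2,\dots$ all pairs $\{x,y\}\subset V_\bQ$ with $x-y\in\Sigma$. Put $N_n=P_1\cup\dots\cup P_n$, and choose an integer $R_n\ge40\max_{x\in N_n}\norm x$. We give $\bR^3$ the maximum norm.

\begin{defi}[Majority pattern]
A \emph{pattern} is a pair $(n,w)\in\bN\times\bN^3$ with $w_1,w_2,w_3\ge R_n$. On the $k$-th coordinate axis, the open intervals
\[
w_k\cdot\big((2\lambda-2,2\lambda-1)+2nl\big),\qquad 1\le\lambda\le n,\quad l\in\bZ,
\]
receive the label $P_\lambda$. For $x\in N_n$, let $U(x)$ be the open set of those $t\in\bR^3$ for which at least two coordinates lie in intervals whose label contains $x$.
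\end{defi}

A set of diameter at most $R_n$ projects into at most one labelled interval on each axis, apart from unlabelled points. Any two majorities share an axis, and each label has two elements. Hence:
\begin{enumerate}
\item[($m_1$)] if $x\ne y$, $t\in U(x)$, $t'\in U(y)$ and $\norm{t-t'}\le R_n$, then $x-y\in\Sigma$;
\item[($m_2$)] a set of diameter at most $R_n$ meets at most three of the sets $U(x)$.
\end{enumerate}

Fix a sequence of patterns in which every pattern occurs infinitely often. Let $n_j$ and $U_j(x)$ refer to its $j$-th term. For scales $r_j>0$ put
\[
\Xi_j=\{0\}\cup\{r_j(R_{n_j},x):x\in N_{n_j}\}\subset\bR\oplus_\infty V .
\]
The diameter of $\Xi_j$ is $\rho_j=r_jR_{n_j}$. Let $\sigma_j$ be the least distance between distinct points of $\Xi_j$, and choose the scales inductively so that $\rho_{j+1}\le\sigma_j/80$. Then $\sum_{i>j}\rho_i\le2\rho_{j+1}\le\sigma_j/40$.

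\begin{defi}[Majority structure]
A \emph{word} is a finitely supported sequence $\xi\in\prod_j\Xi_j$. Its \emph{domain} $\Omega_\xi$ is the open set of those $t\in(0,1)^3$ such that $t\in r_jU_j(x)$ whenever $\xi_j=r_j(R_{n_j},x)$. We set
\[
M_\Sigma=\Big\{\Big(t,\sum_j\xi_j\Big):\xi\text{ a word},\ t\in\Omega_\xi\Big\}\subset\bR^3\oplus_\infty\bR\oplus_\infty V=\ell_\infty^4\oplus_\infty V .
\]
\end{defi}

\begin{lemm}\label{lemm:geometry}
The set $M_\Sigma$ is bounded and $256$-doubling. For $z,z'\in M_\Sigma$, the $V$-component of $z-z'$ is within $\frac1{10}\norm{z-z'}$ of a point of $\Sigma\cup\{0\}$.
\end{lemm}

\begin{proof}
Boundedness is clear. Let $z,z'$ have base points $t,t'$ and words $\xi,\xi'$, and put $d=\norm{z-z'}$. If $\xi=\xi'$, the $V$-component of $z-z'$ is zero. Otherwise let $j$ be the first level at which the words differ. The later levels contribute a vector $e$ of norm at most $\frac1{40}\norm{\xi_j-\xi_j'}$, so
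\begin{equation}\label{eq:first}
d\ge\tfrac{39}{40}\norm{\xi_j-\xi_j'}\qquad\text{and}\qquad\norm e\le d/39 .
\end{equation}
The last assertion follows if the $V$-component of $\xi_j-\xi_j'$ lies in $\Sigma$. Suppose it does not. If one of $\xi_j,\xi'_j$ is zero, then $\norm{\xi_j-\xi'_j}=\rho_j$. If neither is zero, then $\norm{t-t'}>\rho_j$ by ($m_1$). In both cases $\rho_j\le\frac{40}{39}d$, and the $V$-component of $z-z'$ has norm at most $\rho_j/20+d/39<d/10$.

Now let $B\subset M_\Sigma$ have diameter $d>0$. Let $j$ be the last level with $\rho_j>d/4$, or $j=0$ if there is none. The words of the points of $B$ agree at all levels $i<j$, since by \eqref{eq:first} a first difference there would give a distance of at least $\frac{39}{40}\sigma_i\ge78\rho_j>d$. The levels beyond $j$ contribute at most $2\rho_{j+1}\le d/2$ to any difference. Cover the base points of $B$ by $64$ cubes of side $d/4$. If $j\ge1$, then $\xi_j$ takes at most four values over each cube, by ($m_2$). Sorting the points by cube and by this value gives at most $256$ sets of diameter at most $d/2$.
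\end{proof}

\subsection{Linearization via a self-improvement argument}

Let $Y$ be superreflexive, and let $f\colon M_\Sigma\to Y$ satisfy
\begin{equation}\label{eq:f}
\norm{z-z'}\le\norm{f(z)-f(z')}\le D\norm{z-z'}.
\end{equation}
Fix an equivalent uniformly convex norm $|\cdot|\ge\norm\cdot$ on $Y$, and let $L$ be the Lipschitz constant of $f$ for this norm. Each word defines a \emph{sheet} $f_\xi(t)=f(t,\sum_j\xi_j)$ on $\Omega_\xi$. Let $\mathcal K\subset[0,L]^3$ be the closure of the set of triples
\[
\big(|\partial_1f_\xi(t)|,|\partial_2f_\xi(t)|,|\partial_3f_\xi(t)|\big),
\]
taken over all sheets and all their points of Fr\'echet differentiability. Let $(\alpha_1,\alpha_2,\alpha_3)$ be the lexicographic maximum of $\mathcal K$. The next lemma is a uniformly convex version of the extremal principle in \cite{OAI}.

\begin{lemm}\label{lemm:rigid}
For $k\in\{1,2,3\}$ and $\vep>0$ there is $\delta=\delta(k,\vep)>0$ with the following property. Let $T\in Y^3$, and let $G$ be a random element of $Y^3$ with $(|G_1|,|G_2|,|G_3|)\in\mathcal K$ almost surely. If $\big||T_i|-\alpha_i\big|\le\delta$ and $|\bE G_i-T_i|\le\delta$ for all $i\le k$, then $\bE|G_k-T_k|\le\vep$.
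\end{lemm}

\begin{proof}
Consider a sequence of such pairs $(T,G)$ with $\delta\to0$. All the variables are uniformly bounded. We show by induction on $i\le k$ that $|G_i|\to\alpha_i$ in probability. If this holds for the smaller indices, then $(|G_i|-\alpha_i)_+\to0$ in probability, by the compactness of $\mathcal K$ and the definition of $\alpha_i$. On the other hand $\bE|G_i|\ge|\bE G_i|\to\alpha_i$. Together these give the claim for $i$.

Next, $|G_k+T_k|\le|G_k|+|T_k|\to2\alpha_k$ in probability, while $\bE|G_k+T_k|\ge|\bE G_k+T_k|\to2\alpha_k$. So $|G_k+T_k|\to2\alpha_k$ in probability. By uniform convexity $|G_k-T_k|\to0$ in probability, and hence in mean.
\end{proof}

\begin{lemm}\label{lemm:transport}
For every $n$ there is a map $g_n\colon N_n\to Y$ such that, for each of the pairs $\{x,y\}=P_1,\dots,P_n$,
\[
\norm{x-y}-\tfrac1n\le\norm{g_n(x)-g_n(y)}\le D\norm{x-y}+\tfrac1n .
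\]
\end{lemm}

\begin{proof}
\emph{Parameters.} Put $R=R_n$, $B=LR+1$ and $\vep=1/(24n^4)$. Choose integers $w_3,w_2,w_1\ge R$, in this order, such that with $\delta_k=\delta(k,\vep/w_k)$ we have
\[
2B/w_i\le\delta_k\qquad\text{whenever } i<k .
\]
Put $\delta=\min_k\delta_k$ and fix an integer $N\ge2B/\delta$. Choose a sheet $f_\xi$ and a point $t_0$ at which it has a derivative $T=(T_1,T_2,T_3)$ with $\big||T_i|-\alpha_i\big|\le\delta$ for all $i$.

Let $j$ be a level beyond the support of $\xi$ whose pattern is $(n,w)$, and write $r=r_j$ and $U=U_j$. The \emph{cells} of this pattern are the boxes $\prod_k2nw_k[l_k,l_k+1]$ with $l\in\bZ^3$. Let $Q$ be a box of $N\times N\times N$ cells that contains $t_0/r$. The size of $Q$ does not depend on $j$. By differentiability we can therefore take $j$ so large that $rQ\subset\Omega_\xi$ and
\[
|f_\xi(rt)-f_\xi(t_0)-T(rt-t_0)|\le r\qquad(t\in Q).
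\]
For $x\in N_n$ let $\xi^x$ be the word $\xi$ with its $j$-th entry replaced by $r(R,x)$. Its domain is $\Omega_\xi\cap rU(x)$. Define
\[
h_x(t)=r^{-1}\big(f_{\xi^x}(rt)-f_\xi(t_0)-T(rt-t_0)\big),\qquad t\in Q\cap U(x).
\]
Then $|h_x|\le B$, and by \eqref{eq:f}
\begin{equation}\label{eq:meet}
\norm{x-y}\le\norm{h_x(t)-h_y(t)}\le D\norm{x-y}\qquad\text{for } t\in Q\cap U(x)\cap U(y).
\end{equation}

\emph{Tubes.} A \emph{$k$-tube} for $x$ is a box $I_1\times I_2\times I_3\subset Q$ in which $I_k$ is the whole $k$-th side of $Q$, and the other two factors are labelled intervals whose labels contain $x$. It lies in $U(x)$. Let $t$ be uniformly distributed in such a tube, and let $G$ be the derivative of $f_{\xi^x}$ at $rt$. Then $G_i-T_i=\partial_ih_x(t)$. Integrating in the $i$-th direction gives $|\bE G_i-T_i|\le2B/|I_i|$. This is at most $\delta_k$ for every $i\le k$, because $|I_i|=w_i$ for $i<k$ and $|I_k|\ge N$. By Lemma \ref{lemm:rigid},
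\begin{equation}\label{eq:tube}
\text{the mean of $|\partial_kh_x|$ over every $k$-tube for $x$ is at most $\vep/w_k$.}
\end{equation}

\emph{Transport.} Choose a cell of $Q$ uniformly at random. Let $t^1$ be its lowest corner plus an independent uniform point of $\prod_k(0,w_k)$. Put $t^\lambda=t^1+2(\lambda-1)w$ for $\lambda\le n$. The point $t^\lambda$ lies in the chosen cell, and all three of its coordinates have the label $P_\lambda$.

Let $x\in P_\lambda\cap P_\mu$. Join $t^\lambda$ to $t^\mu$ by three segments, changing one coordinate at a time. The segment in direction $k$ lies in a $k$-tube for $x$. Given this tube, the position of the segment in the cross-section is uniform, and so, independently, is the position of the cell along the tube. Integrate $|\partial_kh_x|$ over the full length $2nw_k$ of the cell. By \eqref{eq:tube} and Fubini's theorem, the expected variation of $h_x$ on the segment is at most $2n\vep$. Hence
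\[
\bE|h_x(t^\lambda)-h_x(t^\mu)|\le6n\vep .
\]
There are at most $2n^2$ such triples $(x,\lambda,\mu)$. So for some outcome all these differences are at most $12n^3\vep=\frac1{2n}$. Fix that outcome, and put $g_n(x)=h_x(t^\mu)$, where $\mu$ is the first index with $x\in P_\mu$. If $P_\lambda=\{x,y\}$, then $g_n(x)-g_n(y)$ is within $\frac1n$ of $h_x(t^\lambda)-h_y(t^\lambda)$, and \eqref{eq:meet} completes the proof.
\end{proof}

\begin{lemm}\label{lemm:linear}
There is a linear map $S\colon V\to Y^{\mathcal U}$ with $\norm v\le\norm{Sv}\le D\norm v$ for all $v\in\Sigma$.
\end{lemm}

\begin{proof}
Fix $v_0\in V_\bQ$ such that the closed unit ball around $v_0$ lies in $\Sigma$. Given distinct $x,y\in V_\bQ$, take a rational $a$ between $\norm{x-y}$ and $2\norm{x-y}$. The point $z=x+av_0$ satisfies $z-x,\,z-y\in\Sigma$. So for all large $n$,
\[
\norm{g_n(x)-g_n(y)}\le D(4\norm{v_0}+1)\norm{x-y}+\tfrac2n .
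\]
Thus $g(x)=(g_n(x)-g_n(0))_n$ defines a Lipschitz map $V_\bQ\to Y^{\mathcal U}$, where the finitely many undefined terms are set to $0$. It satisfies $\norm{x-y}\le\norm{g(x)-g(y)}\le D\norm{x-y}$ whenever $x-y\in\Sigma$. Since $\Sigma$ is open, the same is true of its continuous extension to $V$. Let $S$ be the derivative of this extension at some point.
\end{proof}

\subsection{Common subsets of finitely many Banach spaces}

We now choose $\Sigma$ so that several norms are comparable on it.

\begin{theo}\label{theo:min}
Let $E_1,\dots,E_m$ be nonzero finite-dimensional normed spaces. There is a compact $2^{16}$-doubling space $M=M(E_1,\dots,E_m)$ such that
\[
\frac1m\min_i\cl_Y(E_i)\le\cc_Y(M)\le72\min_i\cl_Y(E_i).
\]
The first inequality holds for every superreflexive $Y$, and the second for every infinite-dimensional Banach space $Y$.
\end{theo}

\begin{proof}
Let $V=(E_1\oplus\dots\oplus E_m)_\infty$ and $\Sigma=\{v:\norm v<2\min_i\norm{v_i}\}$. Let $M$ be the closure of $M_\Sigma$, which is compact. A subset of $M$ of diameter $d>0$ lies in the closure of a subset of $M_\Sigma$ of diameter at most $2d$, so $M$ is $256^2$-doubling.

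Let $(h,v)\in\ell_\infty^4\oplus_\infty V$ be a difference of two points of $M_\Sigma$, with norm $d$. Either $\norm h=d$ or $\norm v=d$. In the second case Lemma \ref{lemm:geometry} gives $\norm{v_i}\ge\frac12\cdot\frac9{10}d-\frac1{10}d>d/3$ for every $i$. So the projection of $M$ to $\ell_\infty^4\oplus_\infty E_i$ has distortion at most $3$. Next, let $E$ be a finite-dimensional subspace of an infinite-dimensional $Y$. Intersecting the kernels of finitely many functionals that almost norm $E$, we find a $4$-dimensional $E'\subset Y$ with $\norm e\le2\norm{e+e'}$ for $e\in E$ and $e'\in E'$. Then $E+E'$ is $6$-isomorphic to $E\oplus_\infty E'$, and $E'$ is $4$-isomorphic to $\ell_\infty^4$. This proves the second inequality.

Suppose that $M$ embeds into a superreflexive $Y$ with distortion $D$. Let $S$ be given by Lemma \ref{lemm:linear}, and let $S_i$ be its restriction to $E_i$. For all unit vectors $v_i\in E_i$ we have $(v_1,\dots,v_m)\in\Sigma$, so
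\[
1\le\norm{S_1v_1+\dots+S_mv_m}\le D .
\]
Changing signs and averaging shows that $\norm{S_i}\le D$ for each $i$. Now let each $v_i$ minimize $\norm{S_iv_i}$ on the unit sphere of $E_i$. One of these minima is at least $1/m$, and for that index $\cl_Y(E_i)\le mD$.
\end{proof}

The following way of assembling a sequence of spaces is standard.

\begin{lemm}\label{lemm:glue}
Let $M_1,M_2,\dots$ be compact $K$-doubling spaces. There is a compact $(K+1)$-doubling space $M$ such that, for every Banach space $Y\neq\{0\}$, we have $\cc_Y(M)<\infty$ if and only if $\sup_n\cc_Y(M_n)<\infty$.
\end{lemm}

\begin{proof}
Rescale $M_n$ to have diameter at most $4^{-n}$. Let $M$ be the disjoint union of the $M_n$ and a point $o$. Place each point of $M_n$ at distance $4^{-n}$ from $o$ and from all points of the later pieces. This is a compact metric space. Let $M_n$ be the first piece met by a set $B$. Either $B\subset M_n$, or $B$ has diameter $4^{-n}$ and $B\setminus M_n$ has diameter at most $4^{-n-1}$. So $M$ is $(K+1)$-doubling.

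Clearly $\cc_Y(M)\ge\sup_n\cc_Y(M_n)$. If the supremum is less than $D$, choose $f_n\colon M_n\to Y$ with $0$ in its range and $\frac{d(x,y)}{10D}\le\norm{f_n(x)-f_n(y)}\le\frac{d(x,y)}{10}$. Fix a unit vector $e$, and let $f=4^{-n}e+f_n$ on $M_n$ and $f(o)=0$. Distances that are not within one piece change by a factor between $\frac12$ and $2$, so $f$ is an embedding.
\end{proof}

\begin{proof}[Proof of Theorem \ref{theo:Banach}]
The Banach--Mazur compacta are separable. So each $X_i$ has nonzero finite-dimensional subspaces $E_{i,1}\subset E_{i,2}\subset\cdots$ such that every finite-dimensional subspace of $X_i$ is $2$-isomorphic to a subspace of one of them. Apply Lemma \ref{lemm:glue} to $M_n=M(E_{1,n},\dots,E_{m,n})$. By Theorem \ref{theo:min}, the resulting space embeds into each $X_i$, and it embeds into a superreflexive $Y$ if and only if $\sup_n\min_i\cl_Y(E_{i,n})<\infty$. By monotonicity in $n$, this means that $\sup_n\cl_Y(E_{i,n})<\infty$ for some $i$.
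\end{proof}

\begin{rema}
With $X_1=\ell_p$ and $X_2=\ell_q$, where $1<p<2<q$, we get the counterexample in sequence spaces anticipated in \cite{NY22}. Our argument gives no useful rate for the Euclidean distortion of its $n$-point subsets. We do not know whether Theorem \ref{theo:Banach} holds for all targets $Y$.
\end{rema}

\subsection{Prescribing the exponents of embeddability}

Write $p\to r$ if $p=r$, or $p=2$, or $1\le r\le p\le2$. In these cases $L_p$ embeds linearly and isometrically into $L_r$.

\begin{lemm}\label{lemm:AB}
Let $A\subset[1,\infty)$ and $B\subset(1,\infty)$ be nonempty compact sets such that $p\to r$ holds for no $(p,r)\in A\times B$. For every $\Delta$ there is a compact $2^{16}$-doubling space $M=M[A,B,\Delta]$ that embeds into every $L_p$, and satisfies $\cc_p(M)\le200$ for $p\in A$ and $\cc_r(M)\ge\Delta$ for $r\in B$.
\end{lemm}

\begin{proof}
We first recall why there are $c,\gamma>0$ such that
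\begin{equation}\label{eq:poly}
\cl_{L_r}(\ell_p^n)\ge cn^\gamma\qquad(p\in A,\ r\in B,\ n\in\bN).
\end{equation}
Implicit constants here depend only on $\max B$. There are three cases. If $p<\min\{r,2\}$, the type of $L_r$ gives a lower bound of order $n^{1/p-1/\min\{r,2\}}$. If $p>\max\{r,2\}$, its cotype gives one of order $n^{1/\max\{r,2\}-1/p}$. Finally let $2<p<r$, and suppose that $\norm a_p\le\norm{\sum_ia_ix_i}_r\le D\norm a_p$ for all $a\in\bR^n$. Take independent random signs $\epsilon_i$ and independent $\{0,1\}$-valued variables $\zeta_i$ of mean $n^{-1/2}$. The inequalities of Jensen, Khintchine and Rosenthal \cite{Ro} give
\begin{align*}
n^{r/2p}&\le\bE\Big\|\sum_i\epsilon_i\zeta_ix_i\Big\|_r^r\lesssim\int\bE\Big(\sum_i\zeta_ix_i^2\Big)^{r/2}\\
&\lesssim n^{-1/2}\sum_i\norm{x_i}_r^r+n^{-r/4}\int\Big(\sum_ix_i^2\Big)^{r/2}\le D^r\big(n^{1/2}+n^{r/p-r/4}\big).
\end{align*}
Hence $D^2\gtrsim n^{\min\{1/p-1/r,\,1/2-1/p\}}$. The three cases are disjoint open conditions, and in each the exponent is positive and continuous. So \eqref{eq:poly} follows by compactness.

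For large $n$ choose $p_1,\dots,p_m\in A$, with $m\le1+\log n$, such that every $p\in A$ satisfies $|1/p-1/p_i|\le1/\log n$ for some $i$. For that $i$, the spaces $\ell_p^n$ and $\ell_{p_i}^n$ are $e$-isomorphic. By Theorem \ref{theo:min}, the space $M=M(\ell_{p_1}^n,\dots,\ell_{p_m}^n)$ embeds into every $L_p$, and $\cc_p(M)\le72e<200$ on $A$. On $B$ we have $\cc_r(M)\ge cn^\gamma/(1+\log n)$, which exceeds $\Delta$ for large $n$.
\end{proof}

The exponent $r=1$ needs a separate example. We carry out the construction of \cite{LN} and \cite[Section 1.1]{NY22} in the $5$-dimensional Heisenberg group.

\begin{lemm}\label{lemm:heis}
There are finite metric spaces $H_n$, doubling with a universal constant, such that $\cc_1(H_n)\to\infty$ and $\sup_n\cc_p(H_n)<\infty$ for every $p>2$.
\end{lemm}

\begin{proof}
Give $\mathbb C^2\times\bR$ the product $(u,t)(u',t')=(u+u',t+t'+\operatorname{Im}\ip{u,u'})$. The standard real basis of $\mathbb C^2$ generates the discrete Heisenberg group. For two of its elements write $g'^{-1}g=(u,t)$. Then $t\in\bZ$, and the word metric satisfies $d_W(g,g')\asymp|u|+\sqrt{|t|}$. Naor and Young \cite{NY18} proved that its ball $\mathcal B_n$ of radius $n$ has $\cc_1(\mathcal B_n,d_W)\gtrsim\sqrt{\log n}$.

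For $n\ge3$ put $\vep=\log\log n/\sqrt{\log n}\in(0,1)$. Let $H_n$ be $\mathcal B_n$ with the metric $|u|+\vep d_W(g,g')\asymp|u|+\vep\sqrt{|t|}$. Then $\cc_1(H_n)\gtrsim\vep\sqrt{\log n}\to\infty$. The sets $K_\rho=\{|u|\le\rho,\ |t|\le\rho^2/\vep^2\}$ are symmetric and satisfy $K_\rho K_\rho\subset K_{2\rho}$ and $|K_{2\rho}|=2^6|K_\rho|$. So the usual volume argument bounds the doubling constant independently of $n$.

For $\lambda>0$, the kernel $\exp(-\lambda|u|^2/2+i\lambda t)$ in $(g,g')$ is positive definite. Indeed, it is the Fock kernel $\exp(\lambda\ip{\cdot,\cdot})$ of the $\mathbb C^2$-components, multiplied by a kernel of the form $a(g)\overline{a(g')}$. Hence there is a Hilbert-valued map $\Phi_\lambda$ with
\[
\norm{\Phi_\lambda(g)-\Phi_\lambda(g')}^2=2-2e^{-\lambda|u|^2/2}\cos\lambda t .
\]
This is at most $\min\{4,\lambda|u|^2+\lambda^2t^2\}$, and it is $\gtrsim1$ if $\frac14\le\lambda|t|\le1$. Choose $J\lesssim\log n$ such that $|t|\le4^J$ for all pairs in $\mathcal B_n$. The map $\Psi=(2^j\Phi_{4^{-j}})_{j=0}^J$ into $\ell_p(\ell_2)$ satisfies
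\[
\sqrt{|t|}\lesssim\norm{\Psi(g)-\Psi(g')}\lesssim(\log n)^{1/p}|u|+\sqrt{|t|} .
\]
Pair $\vep\Psi$ with the projection to $\mathbb C^2$. Since $\ell_p(\ell_2)$ embeds isometrically into $L_p$, we get $\cc_p(H_n)\lesssim1+\vep(\log n)^{1/p}$. This is bounded when $p>2$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{theo:spectrum}]
Conditions (b) and (c) are necessary because of the linear embeddings recalled above. For (a) we may assume that $M$ is separable, as otherwise $\mathcal S(M)=\emptyset$. Separable subspaces of ultrapowers of $L_p$ embed isometrically into $L_p$, so $\cc_p(M)$ is the supremum of $\cc_p(F)$ over the finite sets $F\subset M$. Every $n$-point subset of $L_p$ is isometric to a subset of $\ell_p^{n^2}$ \cite{Ba90}, so each function $p\mapsto\cc_p(F)$ is continuous. Thus $p\mapsto\cc_p(M)$ is lower semicontinuous, and the set where it is finite is $F_\sigma$.

Conversely, let $S$ satisfy (a)--(c). If $2\in S$, take $M=[0,1]$. Assume $2\notin S$. By Lemma \ref{lemm:glue} it suffices to find a countable family of compact, uniformly doubling spaces on which $\cc_p$ is bounded exactly when $p\in S$. We take the union of three families. On each of them $\cc_p$ is bounded for every $p\in S$, and each excludes one range of exponents.

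\emph{Exponents $r>2$.} Write $(2,\infty)\setminus S=\bigcap_kG_k$ with decreasing open sets $G_k\subset(2,\infty)$. By a Whitney decomposition, $G_k$ is a countable union of compact intervals $B_{k,j}$ that have open neighborhoods $O_{k,j}\subset G_k$, with each point lying in $O_{k,j}$ for only finitely many $j$. With $\nu=k+j+1$, put
\[
A_{k,j}=\big([1,2-\tfrac1\nu]\cup[2+\tfrac1\nu,\nu]\big)\setminus O_{k,j},
\]
and take the spaces $M[A_{k,j},B_{k,j},k]$. A given $p\in S$ belongs to only finitely many $G_k$, hence to all but finitely many $A_{k,j}$. So $\cc_p$ is bounded on this family. If $r\in(2,\infty)\setminus S$, then for every $k$ it lies in some $B_{k,j}$, so $\cc_r$ is unbounded.

\emph{Exponents $1<r\le2$.} By (b), the sets $S\cap[1,2)$ and $(1,2]\setminus S$ are intervals, the first possibly empty. Choose increasing sequences of nonempty compact sets with
\[
\bigcup_kA_k=(S\cap[1,2))\cup(2,\infty),\qquad\bigcup_kB_k=(1,2]\setminus S .
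\]
Again by (b), no $(p,r)\in A_k\times B_k$ satisfies $p\to r$. On the spaces $M[A_k,B_k,k]$, the distortion $\cc_p$ is bounded for $p\in S$, and $\cc_r$ is unbounded for $r\in(1,2]\setminus S$.

\emph{The exponent $r=1$.} If $1\in S$, nothing more is needed. Otherwise $S\subset(2,\infty)$ by (b), and we add the spaces of Lemma \ref{lemm:heis}.
\end{proof}

\end{document}
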